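# Power savings in the sup-norm bound and the local Weyl law for almost every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge and Zelditch proved that the universal bounds for Laplace eigenfunctions and for the local Weyl remainder improve from O to o when geodesic loops have measure zero, which holds for generic metrics. Later quantitative versions gain a logarithm. We gain a power of the frequency for almost every Gaussian conformal perturbation, of any sufficiently high finite smoothness, of any metric on any closed manifold. With C^∞ perturbations we gain any prescribed subpolynomial factor. We also show that "loops" cannot be replaced by "closed geodesics" in the Sogge–Zelditch theorem, even for analytic metrics.

## 1. Introduction

Let (M,g) be a closed Riemannian manifold of dimension n ≥ 2. Let φ_j be a real orthonormal eigenbasis of P_g = −Δ_g, with eigenvalues λ_j². Put

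$$R_g(\lambda,x)=\sum_{\lambda_j\le\lambda}\varphi_j(x)^2-(2\pi)^{-n}|B^n|\lambda^n,\qquad \delta(p)=\frac{n-1}2-\frac np,\qquad p_c=\frac{2(n+1)}{n-1}.$$

The bounds of Avakumović, Levitan, Hörmander and Sogge are

$$\sup_x|R_g(\lambda,x)|=O(\lambda^{n-1}),\qquad \|\varphi_j\|_p=O(\lambda_j^{\delta(p)})\quad(p_c\le p\le\infty).\tag{1}$$

### Previous results

- Sogge and Zelditch [SZ1] replaced O by o in (1), for p > p_c, provided that at every point the directions of geodesic loops have measure zero. They showed that this holds for Baire-generic metrics. Their remainder estimate overlaps earlier work of Safarov.
- The hypothesis was weakened in [STZ], [SZ2] and [G]. The conclusion is still o(·).
- Bérard [B] and Hassell–Tacy [HT], in nonpositive curvature, and Canzani–Galkowski [CG1], under quantitative non-looping hypotheses, gain log λ in the remainder and (log λ)^{1/2} in the norms.
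- For typical C^ν metrics, the best result I know is due to Canzani–Galkowski [CG2]. For a "predominant" metric, the *integrated* remainder is O(λ^{n−1}/(log λ)^{1/Ω}) for some Ω > 1. They note that a power saving for typical metrics has long been expected.
- Power savings are known in special integrable or arithmetic settings, for example [IS]. Ingremeau–Vogel [IV] obtain one in negative curvature for a frequency-dependent random pseudodifferential operator conjugate to the Laplacian, rather than for the Laplacian of a fixed metric.

### New results

Fix any smooth metric g₀ on M and a real orthonormal basis with P_{g₀}e_i = ν_i e_i.

**Theorem A.** *Let s ≥ n+3, τ > 0 and κ = (n−1)/(2s+1). Let ζ_i be independent standard Gaussians, and set*

$$u=\tau\sum_i\zeta_i(1+\nu_i)^{-(s+n/2)/2}e_i,\qquad g=e^{2u}g_0 .$$

*Almost surely g is C^{s′} for every s′ < s, and there is a constant C such that for all λ ≥ 2,*

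$$\sup_{x\in M}|R_g(\lambda,x)|\le C\lambda^{n-1-\kappa}(\log\lambda)^6 .$$

*Moreover, every φ in the span of the eigenfunctions with λ_j ∈ [λ, λ+λ^{−κ}] satisfies*

$$\|\varphi\|_p\le C\lambda^{\delta(p)}\big(\lambda^{-\kappa/2}\log^3\lambda\big)^{1-p_c/p}\|\varphi\|_2,\qquad p_c<p\le\infty .$$

**Theorem B.** *Let ρ ≥ 1 be nondecreasing, with ρ(λ) = O(λ^ε) for every ε > 0. There is a centred Gaussian random function u ∈ C^∞(M) such that, for each τ > 0, the metric g = e^{2τu}g₀ almost surely satisfies*

$$\sup_x|R_g(\lambda,x)|=O\Big(\frac{\lambda^{n-1}}{\rho(\lambda)}\Big),\qquad \|\varphi_j\|_p=O\Big(\frac{\lambda_j^{\delta(p)}}{\rho(\lambda_j)^{(1-p_c/p)/2}}\Big)\quad(p>p_c).$$

For example, one may take ρ(λ) = exp((log λ)^{0.99}).

Thus the conclusions of Theorems 1.1, 1.2 and 1.4 of [SZ1] hold with a power saving for almost every metric in the sense of Theorem A. Nothing is assumed about curvature, topology or the geodesic flow. Integrating in x gives the same savings in Weyl's law. Letting τ → 0 shows that metrics with a power saving are dense in the C^ν metrics for every integer ν ≥ 4, and that metrics with the saving ρ are dense in the smooth metrics.

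These are almost-everywhere statements. I do not claim a rate for each individual metric whose loops have measure zero, a fixed power for C^∞ metrics, or that κ is optimal.

One could also try to improve [SZ1] by replacing loops with closed geodesics. It has been conjectured that maximal growth occurs only at points through which all geodesics are closed. The conjecture is recorded in [GZ], and is proved for analytic surfaces in [SZ2]. It fails in higher dimensions.

**Theorem C.** *For n ≥ 3 there is a real analytic metric on Sⁿ with a point x, and normalized eigenfunctions with frequencies λ → ∞ and |φ(x)| ≥ cλ^{(n−1)/2}, such that the directions of closed geodesics through x have measure zero.*

### Method

We never approximate the long-time wave propagator, so the logarithmic Ehrenfest time plays no role. We perturb the metric by nonnegative bumps with Gaussian coefficients and take the Fourier transform *in the coefficients*. The dual variables are nonnegative and record how long a wave spends in each bump. In time T a wave can cross only O(T) of the thin sectors around x. Hence the contributions of different sectors have Fourier supports with small overlap, which forces cancellation.

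The overlap argument is of Córdoba–Fefferman type, and this use of the dual variables was suggested by Zhandry's compressed oracles [Z]. We also use Hadamard's parametrix, Pleijel's contour argument, and a self-improving resolvent estimate of the kind familiar from random matrix theory. Random bumps are used to randomize phases in [IV]. Gaussian conformal factors appear in [CJW].

## 2. A general theorem, and the proofs of Theorems A and B

For 0 < ℓ ≤ 1, take a maximal ℓ-separated set {y_j}_{j∈I} in (M,g₀), so that |I| ≲ ℓ^{−n}. Fix smooth functions ψ_j = ψ_j^ℓ with

$$\psi_j\ge0,\qquad\sum_j\psi_j=1,\qquad\operatorname{supp}\psi_j\subset B(y_j,2\ell),\qquad\|\psi_j\|_{C^i}\le C_i\ell^{-i}.$$

A random function u ∈ C⁴(M) *contains noise (ℓ,a)* if it has the law of u′ + aΣω_jψ_j. Here ω is a standard Gaussian vector in ℝ^I, and u′ is an independent random C⁴ function.

**Theorem 1.** *Suppose that for all large integers k, u contains noise (ℓ_k,a_k), where*

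$$2^{-k/(n+3)}\le\ell_k\le k^{-10},\qquad a_k=k^22^{-k}\ell_k^{-1/2}.\tag{2}$$

*Then for g = e^{2u}g₀ there is almost surely a constant C such that, for all large k,*

$$\sup_x|R_g(\lambda,x)|\le Ck^5\ell_k^{(n-1)/2}\lambda^{n-1},\qquad 2^k\le\lambda\le2^{k+1}.$$

**Proof of Theorem A.** For s′ < s, the Gaussian function (1+P_{g₀})^{s′/2}u has bounded pointwise variance, by the local Weyl law for g₀. Hence almost surely u ∈ W^{s′,p} for all finite p. Sobolev embedding gives the stated regularity.

The function u is the standard Gaussian vector associated with 𝓗 = H^{s+n/2}(M), suitably normed. Bounded overlap gives

$$\Big\|\sum c_j\psi_j\Big\|_{H^\alpha}\lesssim\ell^{n/2-\alpha}|c|$$

for integers α ≥ 0, and interpolation gives it for all α ≥ 0. So the map Ψ: ℝ^I → 𝓗, Ψc = aΣc_jψ_j, has norm at most C₁aℓ^{−s}. Take

$$\ell_k=(C_1k^22^{-k})^{2/(2s+1)}.$$

Then (2) holds for large k, and ‖Ψ‖ ≤ 1 when (ℓ,a) = (ℓ_k,a_k).

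Split u into independent parts u₁ + u₂, where u₁ is a standard Gaussian vector in the finite-dimensional range of Ψ. If ω is independent of u, then u₁ has the law of Ψω + (1−ΨΨ*)^{1/2}u₁. So u contains noise (ℓ_k,a_k). Since 2κ < 1, Theorem 1 gives the remainder estimate.

It follows that the sum of φ_j(x)² over λ_j ∈ [λ, λ+λ^{−κ}] is O(λ^{n−1−κ}log⁶λ). Cauchy–Schwarz gives the case p = ∞. Smith [S] proved that ‖φ‖_{p_c} ≲ λ^{δ(p_c)}‖φ‖₂ for spectral clusters of unit width when the metric is C^{1,1}. Hölder's inequality gives the remaining p. ∎

**Proof of Theorem B.** Take ℓ_k = (k⁵ρ(2^{k+1}))^{−2} and a_k as in (2). Since ℓ_k^{−1} = 2^{o(k)}, condition (2) holds for large k. With independent standard Gaussians ω_{k,j}, set

$$u=\sum_{k\ge1}k\,a_k\sum_j\omega_{k,j}\psi_j^{\ell_k}.$$

For each i, the expected C^i norm of the k-th term is at most 2^{−k+o(k)}. So u is almost surely smooth. When τk ≥ 1, splitting each Gaussian into two independent Gaussians shows that τu contains noise (ℓ_k,a_k).

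Theorem 1 now gives the remainder estimate. The jump of R_g(·,x) at λ_j bounds φ_j(x)², and the L^p bounds follow as before. ∎

## 3. A deterministic reduction

Fix B, and let 𝒢_B = {e^{2u}g₀ : ‖u‖_{C⁴} ≤ B}. Throughout Sections 3 and 5, implied constants depend only on (M,g₀) and B.

The geodesic vector fields of metrics in 𝒢_B are uniformly bounded in C³ on bounded sets. So there is r₀ > 0 such that exp_x is a diffeomorphism on the ball of radius 5r₀, with uniform C³ bounds for it and its inverse, jointly in x.

Write r = d_g(x,y). Let Θ = Θ_g(x,y) be the volume density in normal coordinates at x. It is uniformly C² and bounded below. Fix a smooth χ with 0 ≤ χ ≤ 1, equal to 1 on [0,r₀] and to 0 on [2r₀,∞).

From now on z satisfies Re z ≥ 0 and Im z > 0. We write

$$\lambda=|z|,\qquad\eta=\operatorname{Im}z,\qquad\mathcal R=(P_g-z^2)^{-1},$$

and take λ large. For E ≥ 0 we have |E−z²| = |√E−z||√E+z| ≥ λη, so ‖𝓡‖ ≤ 1/(λη). Also |z²−λ²| = 2λη, and Im z² ≥ λη when η ≤ λ/2.

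Define the *outgoing wave* and its *return amplitude* by

$$F_g(y)=\chi'(r)\,r^{-\frac{n-1}2}\,\Theta^{-1/2}e^{izr},\qquad A_g(x,z)=\lambda\int_MF_g\,\mathcal RF_g\,dV_g .$$

There is no complex conjugate in this integral. Trivially,

$$|A_g|\lesssim e^{-2r_0\eta}/\eta.\tag{3}$$

**Proposition 2.** *Let g ∈ 𝒢_B and x ∈ M.*

*(a) If λ^{−1/2} ≤ η ≤ λ/2, then ‖λ𝓡F_g‖₂² ≲ (1+|A_g|)/η.*

*(b) Let λ^{−1/2} ≤ η₀ ≤ 1. If |A_g(x,z)| ≤ η₀/η whenever |z| = λ and η ≥ η₀, then |R_g(λ,x)| ≲ η₀λ^{n−1}log²λ.*

**Proof.** We drop the subscript g, and Δ denotes the Euclidean Laplacian.

For radial f on ℝⁿ supported in the closed ball of radius 2r₀, put Jf = Θ^{−1/2}f(r). The map J preserves L² norms and the bilinear pairing. The polar form of Δ_g gives, for smooth f,

$$PJf=J(-\Delta f)-VJf,\qquad V=\Theta^{1/2}\Delta_g\Theta^{-1/2}=O(1).\tag{4}$$

*Step 1: regularizing δ_x.* Let p_t be the Euclidean heat kernel and h_t = J(χp_t). Then h_t → δ_x as t → 0, and

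$$(\partial_t+P)h_t=-Vh_t-J[\Delta,\chi]p_t .$$

For t ≤ 1, the right side is O(1) in L¹ and O(t^{−n/4}) in L². Nash's inequality holds uniformly on 𝒢_B and gives ‖e^{−tP}‖_{L¹→L²} ≲ t^{−n/4}. By Duhamel's formula,

$$\|h_t-e^{-tP}\delta_x\|_2\lesssim t^{1-n/4}.$$

Fix t = λ^{−2} and h = h_t, so that ‖h‖₂ ≲ λ^{n/2}. Let μ be the spectral measure of h for P. Since e^{2tE} ≤ e² on [0,λ²],

$$\sum_{\lambda_j\le\lambda}\varphi_j(x)^2=\int_{[0,\lambda^2]}e^{2tE}\,d\mu(E)+O(\lambda^{n-2}).$$

Let μ₀ be the spectral measure of p_t for −Δ. Its density is c_nE^{n/2−1}e^{−2tE} ≲ λ^{n−2}, and the corresponding integral is exactly the Weyl main term. Hence

$$R(\lambda,x)=\int_{[0,\lambda^2]}e^{2tE}\,d(\mu-\mu_0)+O(\lambda^{n-2}).\tag{5}$$

Put m(w) = ∫(E−w)^{−1}dμ(E), and define m₀ likewise from μ₀. The density bound gives Im m₀(z²) ≲ λ^{n−2}.

*Step 2: a parametrix.* Let U = (−Δ−z²)^{−1}p_t and Q = J(χU). Then

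$$\|Q\|_2^2\le\|U\|_2^2=\int\frac{d\mu_0}{|E-z^2|^2}\lesssim\frac{\lambda^{n-3}}\eta.$$

By (4),

$$(P-z^2)Q=h-f,\qquad f=J[\Delta,\chi]U+VQ.$$

Taking Fourier transforms shows that

$$U=e^{-tz^2}\Big(\Phi_z-\int_0^te^{t'z^2}p_{t'}\,dt'\Big),\qquad\Phi_z=\frac i4\Big(\frac z{2\pi r}\Big)^{\frac{n-2}2}H^{(1)}_{\frac{n-2}2}(zr).$$

On r₀ ≤ r ≤ 2r₀, the integral is O(e^{−cλ²}) in C¹, while |e^{izr}| ≥ e^{−2r₀λ}. The Hankel asymptotics are uniform for 0 ≤ arg z ≤ π/2. They give, on this annulus,

$$U=c_z\,r^{-\frac{n-1}2}e^{izr}\big(1+O(\lambda^{-1})\big),\qquad\partial_rU=izc_z\,r^{-\frac{n-1}2}e^{izr}\big(1+O(\lambda^{-1})\big),$$

where |c_z| ≍ λ^{(n−3)/2}. Therefore

$$f=2izc_zF+f_1,\qquad\|f_1\|_2^2\lesssim\lambda^{n-3}/\eta.$$

We have 𝓡h = Q + 𝓡f, and 𝓡 is symmetric for the bilinear pairing. So

$$m(z^2)=\int hQ+\int Qf+\int f\,\mathcal Rf.$$

We estimate the three terms.

- The first is ∫χ²p_tU = m₀(z²) + O(e^{−cλ²}η^{−1/2}).
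- The second is O(λ^{n−3}/η). For f₁ this is Cauchy–Schwarz. For F, insert the asymptotics of U and integrate ∫χχ′e^{2izr}dr by parts once.
- The third is O(λ^{n−2}|A| + λ^{n−3}η^{−3/2} + λ^{n−4}η^{−2}), by the bound on ‖𝓡‖.

For η ≥ λ^{−1/2} we conclude that

$$|m(z^2)-m_0(z^2)|\lesssim\lambda^{n-2}\big(|A|+\lambda^{-3/4}/\eta\big),\qquad\operatorname{Im}m(z^2)\lesssim\lambda^{n-2}(1+|A|).\tag{6}$$

*Step 3: proof of (a).* By (6),

$$\|\mathcal Rh\|_2^2=\frac{\operatorname{Im}m(z^2)}{\operatorname{Im}z^2}\lesssim\frac{\lambda^{n-3}(1+|A|)}\eta.$$

Now use 2izc_z𝓡F = 𝓡h − Q − 𝓡f₁ and ‖𝓡‖ ≤ 1.

*Step 4: proof of (b).* Let sin θ₀ = η₀/λ. Let Γ be the counterclockwise arc w = λ²e^{2iθ}, θ₀ ≤ θ ≤ π−θ₀. For E ≥ 0 put

$$\Xi(E)=e^{2tE}1_{E\le\lambda^2}-\frac1{2\pi i}\int_\Gamma\frac{e^{2tw}}{w-E}\,dw.$$

On Γ we have |w−E| ≥ λ² sin θ, so |Ξ| ≲ log λ. For E ≠ λ², Cauchy's formula expresses Ξ(E) as an integral over the omitted arc, which has length O(λη₀). Hence

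$$|\Xi(E)|\lesssim\log\lambda\cdot\min\Big(1,\frac{\lambda\eta_0}{|E-\lambda^2|}\Big).$$

For η₀ ≤ η ≤ λ/2, the hypothesis and (6) give

$$\mu\{|E-\lambda^2|\le\lambda\eta\}\lesssim\lambda\eta\operatorname{Im}m(z^2)\lesssim\lambda^{n-1}\eta.$$

The bound λ^{n−1}η also holds for larger η, because μ has mass O(λⁿ). It holds for μ₀ as well. Summing dyadically,

$$\int|\Xi|\,d(\mu+\mu_0)\lesssim\eta_0\lambda^{n-1}\log^2\lambda.$$

Finally, (6), the hypothesis and symmetry under conjugation give

$$\int_\Gamma|m-m_0|\,|dw|\lesssim\int_{\theta_0}^{\pi/2}\frac{\lambda^{n-2}\eta_0}{\lambda\sin\theta}\,\lambda^2d\theta\lesssim\eta_0\lambda^{n-1}\log\lambda.$$

These two estimates bound the integral in (5). ∎

## 4. A Gaussian square function inequality

Let I be a finite set. Let G₁,…,G_N ⊂ I have at most d elements each, and suppose that each j ∈ I lies in at most D of them, where D ≥ 1. For 0 < L ≤ K put

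$$\Lambda_\nu(\xi)=\sum_{j\in G_\nu}\xi_j,\qquad\Sigma_\nu=\Big\{\xi\in[0,\infty)^I:\ \sum_j\xi_j\le K,\ \Lambda_\nu(\xi)\ge L\Big\}.$$

The *spectrum* of a function on ℝ^I is the support of its Fourier transform, normalized so that e^{iω·ξ} has spectrum {ξ}.

**Lemma 3.** *Let w_ν be continuous functions on ℝ^I with spectrum in Σ_ν, and suppose that Σ|w_ν| ≤ w₀ for a constant w₀. Put W = Σw_ν and 𝒮 = (Σ|w_ν|²)^{1/2}. For every integer q ≥ 1, with 𝔼 the standard Gaussian expectation,*

$$\mathbb E|W|^{2q}\le\Big(\frac{3qDK}L\Big)^q\Big(\mathbb E\,\mathcal S^{2q}+6\sqrt N\,e^{-L^2/(9d)}w_0^{2q}\Big).$$

**Proof.** Let γ be the standard Gaussian density. The squared modulus of the unitary Fourier transform of √γ is the Gaussian density with covariance ¼·Id. Under that density, Λ_ν has variance at most d/4.

Define σ by cutting off the Fourier transform of √γ to the set where |Λ_ν| ≤ L/3 for all ν. Then ‖σ‖₂ ≤ 1 and ‖σ−√γ‖₂² ≤ 2Ne^{−2L²/(9d)}. Hence

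$$\big\||\sigma|^2-\gamma\big\|_1\le3\sqrt N\,e^{-L^2/(9d)}.\tag{7}$$

Expand W^qσ as the sum of the terms w_{ν₁}⋯w_{ν_q}σ. Suppose ξ lies in the spectrum of one such term. Then ξ = ξ′+ξ″, where

$$\xi'\in[0,\infty)^I,\qquad\sum_j\xi'_j\le qK,\qquad\Lambda_{\nu_i}(\xi')\ge L\ \ \forall i,\qquad|\Lambda_\nu(\xi'')|\le L/3\ \ \forall\nu.$$

So every ν_i belongs to 𝒜(ξ) = {ν : Λ_ν(ξ) ≥ 2L/3}, a set that depends only on ξ. Each ν ∈ 𝒜(ξ) has Λ_ν(ξ′) ≥ L/3, whereas the nonnegative numbers Λ_ν(ξ′) sum to at most qDK. Thus |𝒜(ξ)| ≤ 3qDK/L.

Consequently each ξ lies in the spectra of at most (3qDK/L)^q terms. By Plancherel and Cauchy–Schwarz,

$$\int|W|^{2q}|\sigma|^2\le\Big(\frac{3qDK}L\Big)^q\int\mathcal S^{2q}|\sigma|^2.$$

Apply (7) on both sides. ∎

## 5. Proof of Theorem 1

Fix a large k, and let ℓ = ℓ_k and a = a_k satisfy (2). Let 2^k ≤ λ ≤ 2^{k+1}, and put

$$\eta_0=k^3\ell^{(n-1)/2},\qquad v=a\sum_j\omega_j\psi_j,\qquad\Omega=\{\max_j|\omega_j|\le k^2\}.$$

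By (2), we have λ^{−1} ≤ ℓ^{n+3} and λ^{−1/2} ≤ ℓ^{(n−1)/2} ≤ η₀ ≤ 1. Also ℙ(Ω^c) ≤ e^{−k⁴/3}. On Ω,

$$\|v\|_{C^i}\lesssim k^4\lambda^{-1}\ell^{-i-1/2}\qquad(0\le i\le4).\tag{8}$$

In particular ‖v‖_{C⁴} ≲ k⁴ℓ^{1/2} ≤ 1/k, so ‖v‖_{C⁴} ≤ 1 on Ω.

**Proposition 4.** *Let k be large in terms of B. Fix g′ ∈ 𝒢_{B−1}, x ∈ M, and z with 2^k ≤ λ ≤ 2^{k+1} and η₀ ≤ η ≤ k². For g = e^{2v}g′,*

$$\mathbb P\Big(\Omega\cap\Big\{|A_g(x,z)|>\frac{\eta_0}{2\eta}\Big\}\Big)\le e^{-2k^2}.$$

**Proof.** Put ε = k⁸ℓⁿ and β = ℓ^{(n−1)/2}/η. Then

$$\lambda^{-1}\le\beta\le k^{-3},\qquad\varepsilon(\eta^{-1}+\eta^{-2})\le\frac{2\varepsilon}{\eta_0\eta}=2k^5\ell\beta\le2\beta.\tag{9}$$

By (8), on Ω we have

$$\|v\|_{C^2}+\eta\|v\|_\infty+\lambda\|v\|_{C^1}^2\lesssim\varepsilon.\tag{10}$$

*Step 1: linearizing the outgoing wave.* Let r and r′ be the distances from x to y for g and g′, and suppose r′ ≤ 3r₀. Let c_y be the unit speed minimizing g′-geodesic from x to y.

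On Ω, the two geodesic vector fields are bounded in C³. They differ by O(‖v‖_{C¹}) in C⁰ and by O(‖v‖_{C²}) in C¹. By Gronwall's inequality, the same bounds hold for the exponential maps, and hence for their inverses. So Θ_g − Θ_{g′} = O(‖v‖_{C²}), and the two geodesics from x to y, parametrized on [0,1], are O(‖v‖_{C¹}) apart.

Use each of these geodesics as a competitor for the distance in the other metric. Since the integrals of v along the two differ by O(‖v‖²_{C¹}), this gives

$$r=r'+\int_{c_y}v+O(\|v\|_{C^1}^2).$$

Define b(y) ∈ [0,∞)^I and F_ω by

$$b_j(y)=\lambda a\int_{c_y}\psi_j,\qquad F_\omega(y)=e^{i\omega\cdot b(y)}F_{g'}(y).$$

Since |z−λ| ≤ 2η, (10) shows that zr − zr′ − ω·b = O(ε). Thus, on Ω,

$$\widetilde F:=e^{(n+2)v/2}F_g=F_\omega+O_{L^\infty}(\varepsilon).\tag{11}$$

*Step 2: linearizing the operator.* The conformal change formula reads

$$P_g-z^2=e^{-(n+2)v/2}\,\widetilde P\,e^{(n-2)v/2},\qquad\widetilde P=P_{g'}+V_v-z^2e^{2v},$$

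where V_v is the function e^{−(n−2)v/2}Δ_{g′}e^{(n−2)v/2}. Therefore

$$A_g=\lambda\int\widetilde F\,\widetilde P^{-1}\widetilde F\,dV_{g'}.$$

On L²(dV_{g′}) consider

$$H(\omega)=P_{g'}-2\lambda^2v=P_{g'}-\omega\cdot\tilde b(y),\qquad\tilde b_j=2\lambda^2a\psi_j\ge0.$$

This operator is self-adjoint for every real ω. On Ω, (10) gives

$$\widetilde P-(H(\omega)-z^2)=V_v-z^2(e^{2v}-1-2v)-2(z^2-\lambda^2)v=O_{L^\infty}(\lambda\varepsilon).$$

Both operators on the left have inverses of norm O(1/(λη)). So the inverses differ by O(ε/(λη²)).

Put T = k²/(λη), and define for *all* ω

$$Y_\omega=i\lambda\int_0^Te^{it(z^2-H(\omega))}F_\omega\,dt,\qquad W(\omega)=\int F_\omega Y_\omega\,dV_{g'}.$$

For real ω we have ‖Y_ω‖₂ ≲ 1/η, and Y_ω differs from λ(H(ω)−z²)^{−1}F_ω by O(e^{−k²}/η) in L². Combining this with (9) and (11), we get on Ω

$$\|Y_\omega-\lambda\widetilde P^{-1}\widetilde F\|_2\lesssim\beta,\qquad|W-A_g|\lesssim\beta.\tag{12}$$

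Now $\widetilde P^{-1}\widetilde F=e^{(n-2)v/2}\mathcal RF_g$ and β² ≤ 1/η. Proposition 2(a) therefore gives

$$\|Y_\omega\|_2^2\lesssim(1+|W|)/\eta\qquad\text{on }\Omega.\tag{13}$$

*Step 3: sectors.* Partition the g′-unit sphere at x into Borel Voronoi cells C₁,…,C_N of a maximal ℓ-separated set. Then N ≲ ℓ^{1−n}. Using the exponential map of g′, define

$$S_\nu=\exp_x([r_0,2r_0]\,C_\nu),\qquad G_\nu=\{j:\operatorname{supp}\psi_j\cap\exp_x([r_0/2,r_0]\,C_\nu)\ne\emptyset\}.$$

These sets do not depend on ω. Polar coordinates are uniformly bi-Lipschitz on r₀/2 ≤ r′ ≤ 2r₀. Hence |G_ν| ≤ d with d ≲ 1/ℓ, and each j lies in at most D = O(1) of the G_ν.

Write W = Σw_ν, where w_ν = ∫_{S_ν}F_ωY_ω dV_{g′}. The S_ν are disjoint and have volume O(ℓ^{n−1}). For real ω, Cauchy–Schwarz gives

$$\sum_\nu|w_\nu|\le\lambda,\qquad\mathcal S^2=\sum_\nu|w_\nu|^2\lesssim\ell^{n-1}\|Y_\omega\|_2^2.\tag{14}$$

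*Step 4: the spectrum of w_ν.* Put L = λar₀/2 and K = 4λar₀ + 2λ²aT, and define Σ_ν as in Section 4. For y ∈ S_ν, the sum Σ_{j∈G_ν}ψ_j equals 1 on c_y([r₀/2,r₀]). Hence Λ_ν(b(y)) ≥ L. All entries of b and $\tilde b$ are nonnegative and Σψ_j = 1, so

$$b(y)+t\,\tilde b(y')+b(y'')\in\Sigma_\nu\qquad(y\in S_\nu,\ y'\in M,\ y''\in\operatorname{supp}F_{g'},\ 0\le t\le T).$$

The operator H(ω) is a bounded perturbation of P_{g′}, linear in ω. So e^{−itH(ω)}, and with it w_ν, extends to an entire function of ω ∈ ℂ^I. Differentiating ‖e^{−itH(ω)}f‖₂² in t gives

$$\|e^{-itH(\omega)}\|\le\exp\Big(t\sup_{y'}\big(-\operatorname{Im}\omega\cdot\tilde b(y')\big)\Big),\qquad t\ge0.$$

Also |F_ω| = e^{−Im ω·b}|F_{g′}|. Therefore

$$|w_\nu(\omega)|\lesssim\eta^{-1}\exp\Big(\sup_{\xi\in\Sigma_\nu}(-\operatorname{Im}\omega\cdot\xi)\Big).$$

The set Σ_ν is compact and convex. By the Paley–Wiener–Schwartz theorem [H, Theorem 7.3.1], this growth bound implies that w_ν has spectrum in Σ_ν.

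*Step 5: moments.* Take q = k², and let X = (𝔼|W|^{2q})^{1/(2q)}, which is finite by (14). We have

$$3qDK/L\lesssim k^4/\eta,\qquad L^2/d\gtrsim k^4.$$

Apply Lemma 3 with w₀ = λ. Bound 𝒮 by (13) and (14) on Ω, and by λ on Ω^c. Taking 2q-th roots gives

$$X\lesssim\frac{k^2}{\eta^{1/2}}\Big(\frac{\ell^{n-1}(1+X)}\eta\Big)^{1/2}+\lambda^2e^{-ck^2}\lesssim k^2\beta\,(1+X)^{1/2},$$

with constants independent of k. Since k²β ≤ 1, this first gives X ≲ 1, and then X ≲ k²β.

By Markov's inequality, |W| ≤ eX outside an event of probability at most e^{−2k²}. On the rest of Ω, (12) gives

$$|A_g|\le Ck^2\beta\le\tfrac12k^3\beta=\frac{\eta_0}{2\eta}.\qquad∎$$

**End of the proof of Theorem 1.** Let 𝒟_k be the set of (x,z) with 2^k ≤ |z| ≤ 2^{k+1} and η₀ ≤ η ≤ k². For g = e^{2u}g₀, let ℬ_k be the event

$$\|u\|_{C^4}\le B-2\quad\text{and}\quad|A_g|>\eta_0/\eta\ \text{ somewhere on }\mathcal D_k.$$

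Its probability depends only on the law of u, so we may take u = u′+v. On ℬ_k ∩ Ω, the metric g′ = e^{2u′}g₀ lies in 𝒢_{B−1}.

By its definition and the resolvent identity, A_g has Lipschitz constant O(λ²) on 𝒟_k, uniformly over 𝒢_B. Also η₀/η ≥ 1/λ there. Fix a 2^{−4k}-net of 𝒟_k with 2^{O(k)} points. On ℬ_k, some point of the net has |A_g| > η₀/(2η). Conditioning on u′ and applying Proposition 4 at each point of the net,

$$\mathbb P(\mathcal B_k)\le e^{-k^4/3}+2^{O(k)}e^{-2k^2}.$$

This is summable in k. By Borel–Cantelli, almost surely on {‖u‖_{C⁴} ≤ B−2}, we have |A_g| ≤ η₀/η on 𝒟_k for all large k. For η ≥ k² the same inequality follows from (3).

Proposition 2(b) now gives

$$\sup_x|R_g(\lambda,x)|\lesssim k^2\eta_0\lambda^{n-1}=k^5\ell_k^{(n-1)/2}\lambda^{n-1}.$$

Taking the union over integers B completes the proof. ∎

## 6. Proof of Theorem C

Write Sⁿ = {(y,t) ∈ ℝⁿ×ℝ : |y|²+t² = 1}, with t = cos r and y = θ sin r. Let Z = y₁∂_{y₂} − y₂∂_{y₁}, let Rot(α) be its flow, and put X = y₃Z. Then Xt = 0, and X is divergence free for the round volume.

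Define g on covectors by

$$|\xi|_g=|\xi+\xi(X)\,dt|_{\rm round}.$$

The map ξ ↦ ξ + ξ(X)dt has determinant 1. So g is a real analytic metric with the round volume form. For a function f = f(t),

$$\nabla_gf=\nabla_{\rm round}f+(1-t^2)f'(t)X.$$

The last term is divergence free, so Δ_g f = Δ_round f. The normalized zonal harmonics are therefore normalized eigenfunctions of g. They have maximal growth at the north pole x.

Since |dr|_g = 1, the geodesics from x are the integral curves of

$$\nabla_gr=\partial_r-\theta_3\sin^2r\,Z.$$

Along such a curve θ₃ is constant, and θ is rotated by the angle −πθ₃/2 between the poles. On crossing the south pole, θ changes sign. On the way back both θ₃ and the direction of travel are reversed, so the same rotation occurs again.

Thus the geodesic leaving x with velocity θ first returns at time 2π, with velocity Rot(−πθ₃)θ. It is closed only if θ₃ ∈ ℚ or θ₁ = θ₂ = 0. These directions form a set of measure zero. ∎
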